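\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\bL}{\mathbb L}
\newcommand{\bB}{\mathbb B}
\newcommand{\sH}{\mathsf H}
\newcommand{\sJ}{\mathsf J}
\newcommand{\dg}{\Delta_g}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ketbra}[2]{\lvert #1\rangle\langle #2\rvert}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\Res}{Res}

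\begin{document}

\title{Lax pair, well-posedness in the energy space and sharp
uniqueness threshold for the Kirchhoff-Pohozaev equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Lax formulation of the Kirchhoff-Pohozaev equation on a
compact manifold to the energy space $H^1\times L^2$, where it holds
exactly for the solutions that conserve the energy. By inverse spectral
theory we deduce global well-posedness in this class. We then show that
all solutions in $C_t(H^s\times H^{s-1})$ are isospectral, and are
determined by their initial data, if and only if $s>9/8$. For $s\le 9/8$
uniqueness fails for a dense set of smooth data, and it fails in the same
way for the classical Kirchhoff equation. Finally, we prove that on every
compact manifold the restrictions of the equation to finitely many
eigenspaces are Liouville integrable.
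\end{abstract}

\section{Introduction}

Let $(\cM,g)$ be a smooth, compact, connected Riemannian manifold without
boundary. We write $\cL$ for the space of real square integrable functions
with zero mean, $\dg$ for the Laplace-Beltrami operator, and
$D:=(-\dg)^{1/2}$. This paper concerns the Kirchhoff-Pohozaev equation
(KiPo)
\begin{equation}\label{KiPo}
u_{tt}=A^2\dg u,\qquad A:=\frac1{1+\|Du\|^2},
\end{equation}
whose energy, with $v:=u_t$, is
\begin{equation}\label{ham}
H(u,v):=\tfrac12\|v\|^2-\tfrac12A .
\end{equation}
It belongs to the family
\begin{equation}\label{Kir}
u_{tt}=f(\|Du\|^2)\,\dg u,
\end{equation}
in which $f(y)=1+y$ gives the classical Kirchhoff equation. The phase
spaces are $\cH^s:=H^s\times H^{s-1}$, and $\cH^1$ is the energy space.

Pohozaev \cite{P} found a second order conservation law for \eqref{KiPo},
and Boiti and Manfrin \cite{BM} found one of every order. A commuting
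hierarchy and its generating function were then obtained in
\cite{CKV,BHMPa}. In \cite{BHMPb}, Bambusi, Haus, Marrocco and Procesi
discovered a Lax pair $(L,B)$ for solutions $u\in C^2(\R,H^3)$, and
identified the generating function with the perturbative determinant of
$L$. They left open the integrability of KiPo when $\dg$ has eigenvalues
of multiplicity at least three.

As for the Cauchy problem, \eqref{Kir} is locally well-posed in $\cH^s$
for $s\ge3/2$ if $f$ is positive and of class $C^1$ \cite{AP}. Ghisi and
Gobbino constructed finite energy solutions for lacunary data \cite{GG22},
and listed uniqueness in the energy space as an open problem
\cite[Open problem 6]{GG09}. For KiPo, Campos, Killip and Vi\c{s}an
\cite{CKV} proved global well-posedness for $s\ge3/2$ and the existence of
global $C_t\cH^1$ solutions. They point to uniqueness as the only missing
step towards well-posedness in $\cH^1$.

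Here we determine the exact range of validity of the Lax formulation, and
with it that of uniqueness:
\begin{center}
{\it KiPo is isospectral and globally well-posed in $\cH^1$ in the class of
the solutions that conserve the energy. This class contains all $C_t\cH^s$
solutions if and only if $s>9/8$.}
\end{center}
The solutions that we construct at $s=9/8$ start from smooth data and draw
energy from infinite frequency. Their construction does not use
integrability, so it also disproves uniqueness in $C_t\cH^1$ for the
classical Kirchhoff equation. The exponent $9/8$ thus plays for KiPo the
role that Onsager's exponent plays for the Euler equations \cite{Isett}.

We also complete the integrals of \cite{CKV,BHMPa} to a family which makes
KiPo Liouville integrable on every finite sum of eigenspaces, whatever the
multiplicities. In \cite{BHMPa} integrability was proved for the circle,
and for special Fourier supports on tori. We do not construct action-angle
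variables in infinite dimension.

\smallskip

The proofs go as follows. The operator $L$ can be defined on $\cH^1$
through its quadratic form, but $B$ contains the vector $Dv$, which need
not lie in $\cL$. We therefore use a pair of $2\times2$ matrices depending
on a spectral parameter. Along any finite energy solution they satisfy the
Lax equation up to a defect proportional to $\dot H$. For $s>9/8$ this
identity improves the H\"older exponent of $H(t)$ until $H$ is forced to
be constant. When $H$ is constant, an eigenvector of the Lax matrix gives
the Weyl function of a string whose coordinate is the time $t$ and whose
density is $A(t)^2$. By de Branges' theorem, the datum then determines $A$.
For $s=9/8$ we use a lacunary chain of modes, each of which steers the
previous one by parametric resonance.

Some of these ideas have classical antecedents. The central projection
$q=\sqrt A\,(1,Du)$, $\dd\tau=A\dd t$, formally turns KiPo into a
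C.~Neumann system on an infinite dimensional sphere. Our matrices and their
link with Weyl functions are modelled on the finite dimensional theory of
that system \cite{Moser,Mumford}. The Neumann system is known to remain
integrable when it has multiple eigenvalues (see \cite{DH} and the
references therein), and our additional integrals come from the method of
Thimm \cite{Thimm}. The a priori bounds and the existence proof follow
\cite{CKV}, and are included for completeness. Loss of regularity by
parametric resonance goes back to \cite{CDS}, and was used in \cite{GG08}
for \eqref{Kir} with non-Lipschitz $f$. Producing a forcing term from ever
higher frequencies is the principle behind \cite{Christ,DS}.

\section{Main results}

\subsection{Preliminaries and Lax pair in the energy space}

Let $0<\nu_1\le\nu_2\le\dots$ be the eigenvalues of $-\dg$ on $\cL$, and
let $u_j,v_j$ be the components of $u,v$ in an orthonormal basis of real
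eigenfunctions. We use the norms
\[
\|(u,v)\|_{\cH^s}^2:=\sum_j\nu_j^{s-1}(\nu_ju_j^2+v_j^2),\qquad s\ge1 .
\]

\begin{definition}
An $\cH^s$ solution of \eqref{Kir} on an interval $I$ is a curve
$(u,v)\in C(I,\cH^s)$ such that $\dot u_j=v_j$ and
$\dot v_j=-f(\|Du\|^2)\nu_ju_j$ for all $j$. It is called conservative if
its energy $\frac12\|v\|^2+\frac12F(\|Du\|^2)$, where $F'=f$, is constant.
\end{definition}

The Lax operator of \cite{BHMPb} is
\[
L=S\bigl(D^2-A^{-1}\ketbra{Dv}{Dv}\bigr)S,\qquad
S:=\bigl(1+\ketbra{Du}{Du}\bigr)^{-1/2}.
\]
For $(u,v)\in\cH^1$ we define it by the quadratic form
\begin{equation}\label{form}
\psi\mapsto\|DS\psi\|^2-A^{-1}\ip{v}{DS\psi}^2,\qquad S\psi\in H^1 .
\end{equation}
We check in Section \ref{sec.det} that $L$ is self-adjoint and bounded from
below, with compact resolvent. Its eigenvalues are denoted by
$\lambda_1\le\lambda_2\le\dots$

For $\kappa\in\C\setminus\sigma(-\dg)$ we take from \cite{BHMPa,BHMPb} the
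functions
\begin{equation}\label{UVQ}
\begin{gathered}
U:=1-\kappa\sum_j\frac{\nu_ju_j^2}{\nu_j-\kappa}
=A^{-1}-\sum_j\frac{\nu_j^2u_j^2}{\nu_j-\kappa},\\
V:=A-\sum_j\frac{\nu_jv_j^2}{\nu_j-\kappa},\qquad
Q:=\sum_j\frac{\nu_ju_jv_j}{\nu_j-\kappa},\qquad
\Delta:=UV-\kappa Q^2 .
\end{gathered}
\end{equation}
They are all analytic on $\cH^1$, and $\Delta(0)=-2H$. We set
\begin{equation}\label{LB}
\bL(\kappa):=\begin{pmatrix}\kappa Q&U\\-\kappa V&-\kappa Q\end{pmatrix},
\qquad
\bB(\kappa):=\begin{pmatrix}0&1\\-\kappa A^2&0\end{pmatrix},
\end{equation}
so that $\det\bL=\kappa\Delta$.

\begin{theorem}[\textbf{Lax pair}]\label{T.lax}
For an $\cH^1$ solution of KiPo the following are equivalent:
\begin{itemize}
\item[(a)] for all $\kappa\notin\sigma(-\dg)$, the matrix $\bL(\kappa)$ is
$C^1$ in time and $\dot\bL=[\bB,\bL]$;
\item[(b)] all the eigenvalues $\lambda_j$ of $L$ are constant;
\item[(c)] the solution is conservative;
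\item[(d)] $t\mapsto H(u(t),v(t))$ has locally bounded variation.
\end{itemize}
Every $\cH^s$ solution with $s>9/8$ has these properties.
\end{theorem}

\subsection{Well-posedness and the uniqueness threshold}

\begin{theorem}[\textbf{Global well-posedness}]\label{T.gwp}
For every datum in $\cH^1$, KiPo has a conservative $\cH^1$ solution on
$\R$. Any conservative $\cH^1$ solution with the same datum, on any
interval containing $0$, is a restriction of it. For all $s\ge1$ and
$T>0$, the solution map is continuous from $\cH^s$ to $C([-T,T],\cH^s)$.
\end{theorem}

The proof also gives a formula for $A(t)$ in terms of the datum, see
Proposition \ref{P.inv}. The next theorem shows that conservation of energy
cannot be dropped from the statement, and that the range $s>9/8$ in Theorem
\ref{T.lax} is optimal.

\begin{theorem}[\textbf{Non-uniqueness}]\label{T.non}
Let $f\in C^1([0,\infty))$ satisfy $f>0$ and $f'\ne0$ everywhere. There is
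a set of $C^\infty$ data, dense in every $\cH^s$, from each of which issues
an $\cH^{9/8}$ solution of \eqref{Kir}, on some interval $[0,T]$ with
$T>0$, such that
\begin{itemize}
\item[(i)] $(u(t),v(t))\notin\cH^s$ for all $t\in(0,T]$ and all $s>9/8$;
\item[(ii)] the energy at time $T$ is strictly larger than at time $0$.
\end{itemize}
\end{theorem}

By (i), this solution differs at all positive times from the local
$\cH^{3/2}$ solution of \cite{AP}. For general $f$ we do not know whether
uniqueness holds when $9/8<s<3/2$. For KiPo the picture is complete.

\begin{corollary}\label{C.sharp}
If $s>9/8$, each datum in $\cH^s$ has exactly one global $\cH^s$ solution
of KiPo, and this solution preserves the eigenvalues of $L$. If
$1\le s\le9/8$, each datum in a dense set of smooth data has uncountably
many global $\cH^s$ solutions, only one of which preserves the eigenvalues
of $L$.
\end{corollary}

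\begin{proof}
The first claim follows from Theorems \ref{T.lax} and \ref{T.gwp}. For the
second, restrict a solution given by Theorem \ref{T.non} to
$[0,\tau]\subset[0,T]$, and continue it on both sides by conservative
solutions. As $\tau$ varies, the final energy covers a nontrivial interval.
By Theorems \ref{T.lax} and \ref{T.gwp}, exactly one solution is
isospectral.
\end{proof}

\subsection{A complete set of integrals on spectral subspaces}

For $\nu\in\sigma(-\dg)$, let $V_\nu$ be the eigenspace and $n_\nu$ its
dimension. We relabel the components of $u,v$ in $V_\nu$ as
$u_{\nu,i},v_{\nu,i}$, $1\le i\le n_\nu$, and define
\begin{equation}\label{integrals}
I_{\nu,1}:=\Res_{\kappa=\nu}\frac{\Delta(\kappa)}\kappa,\qquad
I_{\nu,r}:=\sum_{i<j\le r}(u_{\nu,i}v_{\nu,j}-u_{\nu,j}v_{\nu,i})^2,
\quad 2\le r\le n_\nu .
\end{equation}
There is one such function for each degree of freedom.

\begin{theorem}\label{T.int}
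The functions \eqref{integrals} are constant along conservative solutions
of KiPo. Let $\Sigma\subset\sigma(-\dg)$ be finite and
$V_\Sigma:=\bigoplus_{\nu\in\Sigma}V_\nu$. On $V_\Sigma\times V_\Sigma$ the
functions $I_{\nu,r}$, $\nu\in\Sigma$, are in involution, their
differentials are independent on an open dense set, and
$2H+1=\sum_{\nu\in\Sigma}I_{\nu,1}$. Hence KiPo is Liouville integrable on
$V_\Sigma\times V_\Sigma$.
\end{theorem}

\section{Proof of the Lax pair result}\label{sec.lax}

Here we prove that (a), (c) and (d) of Theorem \ref{T.lax} are equivalent.
Property (b) is treated in Section \ref{sec.det}, and the case $s>9/8$ in
Section \ref{sec.rigid}. We write
\[
h:=-2H=A-\|v\|^2 .
\]
Along an $\cH^1$ solution, $h$ is a priori only continuous.

\begin{lemma}\label{L.defect}
Along an $\cH^1$ solution of KiPo, the functions $U$, $Q$ and $V-h$ are
$C^1$ in time, and
\begin{equation}\label{odes}
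\dot U=-2\kappa Q,\qquad \dot Q=A^2U-V,\qquad
\frac{d}{dt}(V-h)=2\kappa A^2Q .
\end{equation}
Moreover, with a Riemann-Stieltjes integral on the right,
\begin{equation}\label{defect}
\Delta(\kappa;t')-\Delta(\kappa;t)=\int_t^{t'}U(\kappa)\dd h .
\end{equation}
\end{lemma}

\begin{proof}
We have $V-h=-\kappa\sum_jv_j^2/(\nu_j-\kappa)$. Differentiate term by term
this series, the one for $Q$, and the first series for $U$ in \eqref{UVQ}.
The $j$-th term of each differentiated series is bounded by
$C_\kappa(\nu_ju_j^2+v_j^2)$. On a compact time interval the orbit is
compact in $\cH^1$, so these series converge uniformly. This gives the
first and third identities, as well as
\[
\dot Q=\sum_j\frac{\nu_jv_j^2-A^2\nu_j^2u_j^2}{\nu_j-\kappa}
=(A-V)-A^2(A^{-1}-U)=A^2U-V .
\]
Hence $\Delta-Uh=U(V-h)-\kappa Q^2$ is $C^1$, with derivative
\[
-2\kappa Q(V-h)+2\kappa A^2UQ-2\kappa Q(A^2U-V)=2\kappa Qh=-h\dot U .
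\]
An integration by parts gives \eqref{defect}.
\end{proof}

For $k>0$, we denote by $U_k,Q_k,\Delta_k$ the values at $\kappa=-k^2$, and
we set
\[
p_k:=\sum_j\frac{\nu_j^2u_j^2}{\nu_j+k^2},\qquad
r_k:=\sum_j\frac{\nu_jv_j^2}{\nu_j+k^2},\qquad \cT_k:=p_k+r_k .
\]
As $k\to\infty$, $\cT_k\to0$ uniformly on compact subsets of $\cH^1$. The
following is a form of the coercivity found in \cite{CKV}.

\begin{lemma}\label{L.coer}
On $\cH^1$ one has $1\le U_k=A^{-1}-p_k$, $k^2Q_k^2\le(U_k-1)r_k$, and
\begin{equation}\label{coer}
A\,\cT_k\le Ap_k+r_k\le1-\Delta_k\le A^{-1}\cT_k .
\end{equation}
\end{lemma}

\begin{proof}
The first claim is read from \eqref{UVQ}, and the second is the
Cauchy-Schwarz inequality. Insert both in
$1-\Delta_k=Ap_k+U_kr_k-k^2Q_k^2$, and use $A\le1$.
\end{proof}

\begin{proof}[Proof of the equivalence of (a), (c) and (d)]
One computes
\[
[\bB,\bL]=\begin{pmatrix}\kappa(A^2U-V)&-2\kappa Q\\
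-2\kappa^2A^2Q&-\kappa(A^2U-V)\end{pmatrix}.
\]
By \eqref{odes}, the only possibly nonzero entry of the distribution
$\dot\bL-[\bB,\bL]$ is the lower left one, which equals $-\kappa\dot h$.
Thus (a) and (c) are equivalent. Clearly (c) implies (d).

Assume (d). By Lemma \ref{L.coer}, $U_k\to A^{-1}$ and $\Delta_k\to1$
locally uniformly in time. Letting $k\to\infty$ in \eqref{defect}, we find
that the measure $A^{-1}\dd h$ vanishes on every compact interval. Hence
$\dd h=0$.
\end{proof}

\section{The perturbative determinant in the energy space}\label{sec.det}

In the variable $\varphi=S\psi$, the Rayleigh quotient of \eqref{form} is
\[
\mathcal R(\varphi)=\frac{\|D\varphi\|^2-A^{-1}\ip v{D\varphi}^2}
{\|\varphi\|^2+\ip{Du}\varphi^2},\qquad\varphi\in H^1\setminus\{0\} .
\]
Splitting $v$ into a smooth part and a small part, one gets
$|\ip v{D\varphi}|\le\eps\|D\varphi\|+C_\eps\|\varphi\|$ for every
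$\eps>0$. So the numerator lies between
$\frac12\|D\varphi\|^2-C\|\varphi\|^2$ and $\|D\varphi\|^2$. The form is
therefore closed and bounded from below, and $L$ has compact resolvent.

Since $\mathcal R(\varphi)\le\|D\varphi\|^2/\|\varphi\|^2$, the min-max
principle gives $\lambda_j\le\nu_j$. If $(u',v')\to(u,v)$ in $\cH^1$, the
corresponding quotients satisfy
$|\mathcal R'-\mathcal R|\le o(1)(\mathcal R+C')$ uniformly in $\varphi$,
for a suitable constant $C'$. Hence each $\lambda_j$ is continuous on
$\cH^1$.

\begin{proposition}\label{P.prod}
For all $(u,v)\in\cH^1$ one has $\sum_j(\nu_j-\lambda_j)/\nu_j<\infty$ and
\begin{equation}\label{prod}
\Delta(\kappa)=\prod_{j\ge1}\frac{\lambda_j-\kappa}{\nu_j-\kappa}.
\end{equation}
\end{proposition}

\begin{proof}
A superscript $N$ will refer to the projection of $(u,v)$ on the first $N$
modes. For this projection \eqref{prod} is the identity between finite
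determinants proved in \cite[Theorem 2.4]{BHMPb}.

Let $\eps>0$. By \eqref{coer} and the convergence of $\lambda_1^N$, there
is $k$ such that $\lambda_1^N+k^2>0$ and $\Delta_k^N\ge(1+\eps)^{-1}$ for
all $N$. Since $1+\sum a_j\le\prod(1+a_j)$ for $a_j\ge0$, we obtain
\[
\sum_{\nu_j\ge k^2}\frac{\nu_j-\lambda_j^N}{2\nu_j}
\le\sum_j\frac{\nu_j-\lambda_j^N}{\lambda_j^N+k^2}
\le\frac1{\Delta_k^N}-1\le\eps .
\]
The tails of the products are thus controlled uniformly in $N$. As
$\lambda_j^N\to\lambda_j$ and $\Delta^N\to\Delta$, both claims follow by
letting $N\to\infty$.
\end{proof}

\begin{proof}[Proof of the equivalence of (b) and (c)]
By \eqref{prod}, the sequence $(\lambda_j)$ determines $\Delta$.
Conversely, the orders of the zeros and poles of $\Delta$ determine
$(\lambda_j)$. So (b) holds if and only if $\Delta$ is constant in time.
By \eqref{defect} and $\Delta(0)=h$, this happens if and only if $h$ is
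constant.
\end{proof}

\section{Conservation of the energy for $s>9/8$}\label{sec.rigid}

We now complete the proof of Theorem \ref{T.lax}. Consider an $\cH^s$
solution with $s>9/8$ on a compact interval of length at most $1$.
Decreasing $s$, we may assume that
\[
\alpha:=2(s-1)\in(\tfrac14,\tfrac12).
\]
We write $[\,\cdot\,]_\theta$ for the H\"older seminorm in time of exponent
$\theta$. Constants may depend on the solution and on the exponents, but
not on $k$.

\begin{lemma}\label{L.holder}
For $k\ge1$ and $\theta\in[\alpha,1]$ one has
$|1-\Delta_k|\le Ck^{-\alpha}$ and $[U_k]_\theta\le Ck^{\theta-\alpha}$.
\end{lemma}

\begin{proof}
Both $\nu/(\nu+k^2)$ and $k\sqrt\nu/(\nu+k^2)$ are at most
$(\sqrt\nu/k)^\alpha$. Hence $\cT_k+k|Q_k|\le Ck^{-\alpha}$, and Lemmas
\ref{L.defect} and \ref{L.coer} give
\[
|1-\Delta_k|+|A^{-1}-U_k|\le Ck^{-\alpha},\qquad
|\dot U_k|\le Ck^{1-\alpha}.
\]
Let $\delta=|t'-t|>0$. If $k\delta\le1$, the second bound gives
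$|U_k(t')-U_k(t)|\le Ck^{-\alpha}(k\delta)$. If $k\delta>1$, then
$|U_k-U_{1/\delta}|\le C\delta^\alpha$, and therefore
$|U_k(t')-U_k(t)|\le C\delta^\alpha=Ck^{-\alpha}(k\delta)^\alpha$. In both
cases the increment is at most $Ck^{-\alpha}(k\delta)^\theta$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T.lax}]
Let $t<t'$ and $\delta:=t'-t$. Formula \eqref{defect} can be written as
\[
U_k(t')\bigl(h(t')-h(t)\bigr)
=\Delta_k(t')-\Delta_k(t)+\int_t^{t'}\bigl(h-h(t)\bigr)\dot U_k\dd\tau .
\]
Since $U_k\ge1$ and $h$ is bounded, the choice $k=1/\delta$ shows that
$h\in C^\alpha$. Thus
\[
\beta_*:=\sup\{\beta\le1:\ h\in C^\beta\}\ge\alpha .
\]
Let $0<\beta<\beta_*$ and $\theta\in[\alpha,1]$ satisfy $\theta+\beta>1$.
Applying Young's inequality \eqref{young} to \eqref{defect}, we get from
Lemma \ref{L.holder}
\begin{equation}\label{boot}
|h(t')-h(t)|\le C\bigl(k^{-\alpha}+k^{\theta-\alpha}\delta^{\theta+\beta}\bigr)
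\qquad\text{for all }k\ge1 .
\end{equation}

Suppose that $\beta_*\le1-\alpha$. Any $\theta\in(1-\beta_*,1)$ is then
larger than $\alpha$, and is admissible in \eqref{boot} with $\beta$ close
to $\beta_*$. Taking $k=\delta^{-1/\theta}$ we obtain
$h\in C^{\alpha/\theta}$, so $\beta_*\ge\alpha/\theta$. Letting
$\theta\downarrow1-\beta_*$ gives
\[
\beta_*(1-\beta_*)\ge\alpha>\tfrac14,
\]
which is impossible.

Therefore $\beta_*>1-\alpha$, and we can take $\theta=\alpha$ and
$\beta>1-\alpha$ in \eqref{boot}. Letting $k\to\infty$ we find
$|h(t')-h(t)|\le C\delta^{\alpha+\beta}$. Since $\alpha+\beta>1$, $h$ is
constant.
\end{proof}

\section{The Weyl function and global well-posedness}\label{sec.gwp}

The vector $(1,m)^T$ is an eigenvector of $\bL(\kappa)$ if and only if $m$
is a root of
\[
P(m):=Um^2+2\kappa Qm+\kappa V .
\]
We denote by $\C_+$ the open upper half-plane.

\begin{lemma}\label{L.weyl}
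Let $(u,v)\in\cH^1$ and $\kappa\in\C_+$. Then $P$ has exactly one root
$m(\kappa)$ in $\C_+$. This root is simple and holomorphic in $\kappa$.
Along a conservative solution it satisfies
\begin{equation}\label{ric}
\dot m+m^2+\kappa A^2=0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{UVQ},
\begin{equation}\label{square}
-\frac{P(m)}\kappa=-\frac{m^2}\kappa-A
+\sum_j\frac{\nu_j(mu_j-v_j)^2}{\nu_j-\kappa}.
\end{equation}
For real $m$ the imaginary part of the right hand side is positive, unless
$m=0$ and $v=0$, in which case its value is $-A\neq0$. The coefficient of
$m^2$ also has positive imaginary part. Therefore, for every $\tau\ge0$,
the polynomial $-P(m)/\kappa+i\tau(m^2+1)$ has degree two and no real root.
Its roots tend to $\pm i$ as $\tau\to\infty$. By continuity, $P$ has one
root in each open half-plane.

By the implicit function theorem, $m$ is holomorphic in $\kappa$, and it
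is $C^1$ in time when $h$ is constant. In that case \eqref{odes} gives the
polynomial identity
\[
\partial_tP-(m^2+\kappa A^2)\,\partial_mP=-2mP .
\]
Evaluating it at the simple root $m(\kappa)$ gives \eqref{ric}.
\end{proof}

In the next statement we use the terminology of Appendix \ref{app}.

\begin{proposition}\label{P.inv}
Consider a conservative $\cH^1$ solution of KiPo on $[0,T]$. Let $m_0$ be
the function that Lemma \ref{L.weyl} associates with its initial datum, and
let $\sH$ be the canonical system with Weyl function $m_0$. Set
$\chi(t):=\int_0^t(1+\tau^2)A(\tau)^2\dd\tau$. Then
\begin{equation}\label{inv}
\chi^{-1}(x)=\frac{\sH_{12}(x)}{\sH_{22}(x)}\qquad
\text{for a.e. }x\in[0,\chi(T)] .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\kappa\in\C_+$ and let $\psi(t):=\exp\int_0^tm(\kappa;\tau)\dd\tau$.
By \eqref{ric}, $\ddot\psi=-\kappa A^2\psi$. Hence the vector
$Y:=(\dot\psi,\ \psi-t\dot\psi)^T$ satisfies
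\[
\sJ\dot Y=-\kappa A^2\begin{pmatrix}t^2&t\\t&1\end{pmatrix}Y,
\qquad \frac{Y_1}{Y_2}=\frac m{1-tm}.
\]
The function $\kappa\mapsto m(\kappa;T)/(1-Tm(\kappa;T))$ maps $\C_+$
holomorphically into itself. By Theorem \ref{T.dB} it is the Weyl function
of a canonical system $\sH'$. Define
\[
\widetilde\sH(\chi(t)):=\frac1{1+t^2}\begin{pmatrix}t^2&t\\t&1\end{pmatrix}
\quad(0\le t\le T),\qquad
\widetilde\sH(\chi(T)+x):=\sH'(x)\quad(x>0).
\]
In the variable $x=\chi(t)$, the vector $Y$ solves the system
$\widetilde\sH$ on $[0,\chi(T)]$. By the choice of $\sH'$, its continuation
beyond $\chi(T)$ is square integrable. So the Weyl function of
$\widetilde\sH$ is $Y_1(0)/Y_2(0)=m_0$. The uniqueness part of Theorem
\ref{T.dB} gives $\widetilde\sH=\sH$ almost everywhere, and \eqref{inv}
follows.
\end{proof}

\begin{corollary}\label{C.uni}
Two conservative $\cH^1$ solutions of KiPo with the same initial datum
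coincide on their common interval of definition.
\end{corollary}

\begin{proof}
By time reversal it is enough to consider an interval $[0,T]$. By
\eqref{inv} and continuity, $\chi_1^{-1}=\chi_2^{-1}$ on
$[0,\min_i\chi_i(T)]$. At the right endpoint one of these functions equals
$T$, hence both do. So $\chi_1=\chi_2$ on $[0,T]$, and $A_1=A_2$. Each
component of the two solutions then solves the same linear Cauchy problem.
\end{proof}

\begin{lemma}\label{L.comp}
Let $s\ge1$, $T>0$, and let $K\subset\cH^s$ be compact. The conservative
$\cH^1$ solutions of KiPo on $[-T,T]$ with datum in $K$ form a compact
subset of $C([-T,T],\cH^s)$.
\end{lemma}

\begin{proof}
Choose $k$ such that $1-\Delta_k\le\frac12$ on $K$. As $\Delta_k$ is
conserved, \eqref{coer} gives $Ap_k+r_k\le\frac12$ at all times. By Lemma
\ref{L.coer}, it follows that $A^{-1}\le2U_k$ and
$|\dot U_k|=2k^2|Q_k|\le2k\sqrt{U_k}$. Hence $A^{-1}\le C$ on $[-T,T]$,
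with $C$ depending only on $K$ and $T$. The norm $\|v\|$ is bounded by
conservation of energy. Using \eqref{coer} again, we obtain
\begin{equation}\label{tails}
\cT_k(t)\le C^2\,\cT_k(0)\qquad\text{for all }k>0,\ |t|\le T .
\end{equation}

We claim that the tails
$\sum_{\nu_j\ge R^2}\nu_j^{s-1}(\nu_ju_j^2+v_j^2)$ tend to zero as
$R\to\infty$, uniformly in $|t|\le T$ and in the solution.

For $s=1$ they are at most $2\cT_R(t)$, and \eqref{tails} applies. For
$1<s<2$ we use
\[
\int_R^\infty\frac{\nu\,k^{2s-3}}{\nu+k^2}\dd k
=\nu^{s-1}\int_{R/\sqrt\nu}^\infty\frac{y^{2s-3}}{1+y^2}\dd y .
\]
Together with \eqref{tails}, this bounds the tails by a constant times
$\int_R^\infty k^{2s-3}\cT_k(0)\dd k$, which tends to zero uniformly on
$K$. For $s\ge2$, the case $s=3/2$ shows that
$\dot A=-2A^2\sum_j\nu_ju_jv_j$ exists and is uniformly bounded. By
Gronwall's lemma, each $v_j^2+A^2\nu_ju_j^2$ is at most a fixed multiple of
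its initial value. This proves the claim.

Each pair $(u_j,v_j)$ is uniformly bounded in $C^1([-T,T])$. The claim and
the Arzel\`a-Ascoli theorem then give relative compactness. Finally, a
uniform limit of conservative solutions is a conservative solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.gwp}]
For data with finitely many modes, KiPo is a Hamiltonian ordinary
differential equation, whose solutions are global because $A\le1$. Apply
Lemma \ref{L.comp} to the set formed by a datum and its truncations. This
gives a conservative solution on every interval $[-T,T]$. By Corollary
\ref{C.uni} these solutions are unique, and they define a solution on $\R$.

If a sequence of data converges in $\cH^s$, the corresponding solutions
lie in a compact subset of $C([-T,T],\cH^s)$. By Corollary \ref{C.uni}
they have only one limit point, so they converge.
\end{proof}

\begin{remark}
Sections \ref{sec.lax} and \ref{sec.rigid} and the proof of Corollary
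\ref{C.uni} do not use the discreteness of the spectrum. With spectral
integrals in place of sums, they apply to any nonnegative self-adjoint
operator, as in \cite{CKV}. In particular, uniqueness of conservative
solutions and unconditional uniqueness for $s>9/8$ also hold on $\R^d$.
\end{remark}

\section{Construction of non-conservative solutions}\label{sec.non}

This section proves Theorem \ref{T.non}. The energy of the $(n+1)$-th mode
of a lacunary chain enters the coefficient of the equation. If it
oscillates at twice the frequency of the $n$-th mode, it amplifies or damps
that mode, according to its phase. We first drive a chain of $N$ modes by a
small artificial term acting from the top. This term then disappears as
$N\to\infty$.

\subsection{Parameters and initial datum}

Fix a datum $(u^*,v^*)$ in a finite sum $W$ of eigenspaces, and let
$d_*:=\|Du^*\|^2$. Rescaling time, we assume $f(d_*)=1$, and we set
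$\mu:=f'(d_*)\neq0$. Our solution will keep $\|Du\|^2$ arbitrarily close
to $d_*$. We may therefore modify $f$ away from $d_*$, and assume that
$f\in C^1(\R)$ and $\frac12\le f\le\frac32$.

Let $b$ be a large parameter. By Weyl's law we can choose, for $n\ge0$,
eigenvalues $k_n^2$ of $-\dg$, with normalized eigenfunctions
$\varphi_n\perp W$, such that
\[
b^{\,2^{n+4}-n-8}\le k_n\le2\,b^{\,2^{n+4}-n-8}.
\]
For $n\ge1$ we define
\[
\eps_n:=b^{\,2-2^{n+2}},\qquad\Gamma_n:=k_n\eps_{n+1},\qquad
\ell_n:=\Gamma_n^{1/2},\qquad t_n:=\frac{30\,\ell_n}{|\mu|\Gamma_n},
\qquad T:=t_1 .
\]
Here $\eps_n$ is the energy that the $n$-th mode will reach, $\Gamma_n$ is
the rate at which it can be amplified, and $t_n$ is the time this takes.

In this section, $O(\cdot)$, $o(\cdot)$ and $\asymp$ refer to
$b\to\infty$. They are \emph{uniform in $n$, $N$ and $t$}, and may depend
on $f,u^*,v^*$. From the definitions,
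\begin{gather}
\eps_1+T=o(1),\quad\eps_{n+1}=o(\eps_n),\quad t_{n+1}=o(t_n),\quad
k_{n-1}=o(\Gamma_n),\quad\Gamma_n=o(k_n),\label{par1}\\
k_n^{1/4}\eps_n\asymp b^{-n/4},\qquad\ell_n\ge k_n^{1/6}.\label{par2}
\end{gather}
The initial datum is
\begin{equation}\label{datum}
u(0)=u^*,\qquad
v(0)=v^*+\sum_{n\ge1}\bigl(\eps_ne^{-\ell_n}\bigr)^{1/2}\varphi_n .
\end{equation}
By \eqref{par2} it is smooth, and it tends to $(u^*,v^*)$ in every $\cH^s$
as $b\to\infty$. So it suffices to construct the solution for all large
$b$.

\subsection{The driven system}

Fix $N\ge1$ and write
\[
u=w+\sum_{n=1}^Nk_n^{-1}x_n\varphi_n,\qquad
v=\dot w+\sum_{n=1}^Ny_n\varphi_n,\qquad w\in W .
\]
We use polar coordinates $(x_n,y_n)=\rho_n(\sin\theta_n,\cos\theta_n)$, and
set $d_0:=\|Dw\|^2$ and
\[
d_n:=d_{n-1}+x_n^2,\qquad E_n:=y_n^2+F(d_n)-F(d_{n-1}),\qquad
s_n:=\sin2\theta_n .
\]
Note that $E_n\ge\rho_n^2/2$. Let
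$\phi(\xi):=\max\{-1,\min\{1,20\xi\}\}$. On the set where all the $\rho_n$
are positive, define recursively $\zeta_1:=0$ and
\begin{equation}\label{feedback}
\xi_n:=\log\frac{E_n}{\eps_n}-\zeta_n,\qquad
\zeta_{n+1}:=\sgn(\mu)\,\phi(\xi_n)\,s_n,\qquad1\le n\le N .
\end{equation}
Thus $\eps_ne^{\zeta_n}$ is the value that we want $E_n$ to take, $\xi_n$
measures the error, and $|\zeta_n|\le1$. Finally put
\[
X_n:=x_n^2\quad(n\le N),\qquad
X_{N+1}:=\tfrac12\eps_{N+1}e^{\zeta_{N+1}},\qquad\xi_{N+1}:=0 .
\]
The driven system is
\begin{equation}\label{driven}
\ddot w=-c\,D^2w,\quad\dot x_n=k_ny_n,\quad\dot y_n=-c\,k_nx_n,\qquad
c:=f(d_N+X_{N+1}),
\end{equation}
with the truncation of \eqref{datum} as initial datum. The vector field is
locally Lipschitz. Each block solves a linear equation with coefficient
$c\in[\frac12,\frac32]$, so the solution is global and no $\rho_n$
vanishes. For the same reason, on $[0,T]$ one has $\dot d_0=O(1)$ and
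$d_0=d_*+o(1)$. At time zero, $s_n=\zeta_n=0$ and $\xi_n=-\ell_n$.

Let $T'\in(0,T]$ be the largest time such that
\begin{equation}\label{apriori}
\rho_n^2\le4\eps_n\quad\text{on }[0,T'],\qquad1\le n\le N .
\end{equation}

\begin{lemma}\label{L.xi}
Almost everywhere on $[0,T']$, for $1\le n\le N$, one has
\begin{equation}\label{xidot}
\dot\xi_n=-\mu k_ns_nX_{n+1}+o(\Gamma_n),\qquad
\text{and in particular}\quad\dot\xi_n=O(\Gamma_n).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{apriori}, all the arguments of $f$ and $F$ are $d_*+o(1)$. Hence
\begin{equation}\label{basic}
\begin{gathered}
c=1+o(1),\qquad E_n=(1+o(1))\rho_n^2,\\
\dot\theta_n=k_n(\cos^2\theta_n+c\sin^2\theta_n)=(1+o(1))k_n .
\end{gathered}
\end{equation}
Since $\frac d{dt}x_n^2=k_n\rho_n^2s_n$, differentiating $E_n$ gives
\[
\dot E_n=-\bigl(c-f(d_n)\bigr)k_n\rho_n^2s_n
+\bigl(f(d_n)-f(d_{n-1})\bigr)\dot d_{n-1}.
\]
By the mean value theorem and \eqref{par1},
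\[
c-f(d_n)=(\mu+o(1))\sum_{j=n+1}^{N+1}X_j=\mu X_{n+1}+o(\eps_{n+1}).
\]
Moreover $f(d_n)-f(d_{n-1})=O(\rho_n^2)$, and
\[
|\dot d_{n-1}|\le|\dot d_0|+4\sum_{1\le j<n}k_j\eps_j
=O(k_{n-1})=o(\Gamma_n).
\]
Therefore $\dot E_n/E_n=-\mu k_ns_nX_{n+1}+o(\Gamma_n)$.

It remains to show that $|\dot\zeta_n|\le4k_{n-1}$, which is
$o(\Gamma_n)$. This is trivial for $n=1$. If it holds for $n$, then
$|\dot\xi_n|\le(4|\mu|+1)\Gamma_n$ for large $b$. Hence, by
\eqref{feedback} and \eqref{par1},
\[
|\dot\zeta_{n+1}|\le20|\dot\xi_n|+2|\dot\theta_n|
\le20(4|\mu|+1)\Gamma_n+3k_n\le4k_n .\qedhere
\]
\end{proof}

The next lemma says that when the $(n+1)$-th mode follows its target, the
error of the $n$-th mode decreases.

\begin{lemma}\label{L.window}
Let $b$ be large, $1\le n\le N$ and $J=[t,t+\pi/k_n]\subset[0,T']$. Assume
that $|\xi_{n+1}|\le\frac1{10}$ on $J$ and that $|\xi_n(t)|\ge\frac1{15}$.
Then
\[
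|\xi_n(t+\pi/k_n)|\le|\xi_n(t)|-\tfrac14|\mu|\,\eps_{n+1}.
\]
\end{lemma}

\begin{proof}
By \eqref{xidot}, $\xi_n$ varies by $O(\eps_{n+1})=o(1)$ on $J$. So it has
constant sign there, and $|\xi_n|\ge\frac1{20}$. Consequently
$\zeta_{n+1}=\varsigma s_n$ on $J$, with the constant
$\varsigma:=\sgn(\mu\xi_n(t))$.

We claim that
\begin{equation}\label{average}
k_n\int_Js_nX_{n+1}\dd\tau
=\frac{\eps_{n+1}}2\,k_n\int_Js_ne^{\zeta_{n+1}+\xi_{n+1}}\dd\tau
+o(\eps_{n+1}).
\end{equation}
For $n=N$ this holds by definition. For $n<N$ we have
$\frac d{dt}(x_{n+1}y_{n+1})=k_{n+1}(y_{n+1}^2-cx_{n+1}^2)$, so
\eqref{basic} gives
\[
x_{n+1}^2=\frac{E_{n+1}}2-\frac1{2k_{n+1}}\frac d{dt}(x_{n+1}y_{n+1})
+o(\eps_{n+1}).
\]
We integrate the middle term by parts, using $|s_n|\le1$ and
$\int_J|\dot s_n|=O(1)$. Its contribution is
$O(\eps_{n+1}k_n/k_{n+1})=o(\eps_{n+1})$, which proves \eqref{average}.

Integrating \eqref{xidot} over $J$, we obtain
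\[
|\xi_n(t+\pi/k_n)|-|\xi_n(t)|
=-\frac{|\mu|\eps_{n+1}}2
\Bigl(k_n\int_J\varsigma s_n\,e^{\varsigma s_n+\xi_{n+1}}\dd\tau+o(1)\Bigr).
\]
By \eqref{basic}, $\theta_n(\tau)=\theta_n(t)+k_n(\tau-t)+o(1)$ on $J$.
Hence
\[
k_n\int_J\varsigma s_ne^{\varsigma s_n}\dd\tau
=\int_0^\pi\sin2\theta\,\sinh(\sin2\theta)\dd\theta+o(1)\ge\frac\pi2+o(1).
\]
The factor $e^{\xi_{n+1}}$ changes this quantity by at most
$\pi e(e^{1/10}-1)<1$. Since $\frac\pi2-1>\frac12$, the lemma follows.
\end{proof}

\begin{proposition}\label{P.lock}
For $b$ large, independently of $N$, one has $T'=T$. Moreover
$E_n\ge\eps_n/4$ on $[t_n,T]$ for $1\le n\le N$.
\end{proposition}

\begin{proof}
We prove by downward induction on $n$ that
\begin{equation}\label{lock}
\xi_n\le\tfrac1{10}\ \text{ on }[0,T'],\qquad
|\xi_n|\le\tfrac1{10}\ \text{ on }[0,T']\cap[t_n,\infty).
\end{equation}
This is trivial for $n=N+1$. Assume it for $n+1$. All times below are
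understood to lie in $[0,T']$.

On $[0,t_{n+1}]$, \eqref{xidot} gives
$|\xi_n+\ell_n|=O(\Gamma_nt_{n+1})=o(\ell_n)$. So
$-2\ell_n\le\xi_n\le-1$ there.

Next consider the times $\tau_j:=t_{n+1}+j\pi/k_n$, $j\ge0$. On an interval
of length at most $\pi/k_n$, $\xi_n$ varies by $o(1)$. By Lemma
\ref{L.window} and the inductive hypothesis, whenever
$|\xi_n(\tau_j)|\ge\frac1{15}$ the next value is closer to zero by at least
$|\mu|\eps_{n+1}/4$. So the sequence $\xi_n(\tau_j)$ increases until it
enters $(-\frac1{15},\frac1{15})$. From then on,
$|\xi_n|\le\frac1{15}+o(1)<\frac1{10}$ at all times. The first phase has at
most $1+8\ell_n/(|\mu|\eps_{n+1})$ steps, so it cannot last beyond the time
\[
t_{n+1}+\frac\pi{k_n}+\frac{8\pi\ell_n}{|\mu|\Gamma_n}
=\Bigl(\frac{8\pi}{30}+o(1)\Bigr)t_n<t_n .
\]
This proves \eqref{lock}.

It follows that $E_n=\eps_ne^{\zeta_n+\xi_n}\le e^{11/10}\eps_n$ on
$[0,T']$. By \eqref{basic}, $\rho_n^2\le\frac72\eps_n$ there. This strictly
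improves \eqref{apriori}, so $T'=T$. Finally, on $[t_n,T]$ we have
$E_n\ge e^{-11/10}\eps_n\ge\eps_n/4$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{T.non}]
Fix $b$ large and let $N\to\infty$. The functions $(w,\dot w)$, and
$(x_n,y_n)$ for each $n$, are bounded in $C^1([0,T])$ uniformly in $N$.
Along a diagonal subsequence they all converge uniformly. By
\eqref{apriori} and $X_{N+1}\to0$, the coefficient $c$ converges uniformly
to $f(\|Du\|^2)$, where
\[
u:=w+\sum_{n\ge1}k_n^{-1}x_n\varphi_n,\qquad
v:=\dot w+\sum_{n\ge1}y_n\varphi_n
\]
are built from the limit functions. So $(u,v)$ solves \eqref{Kir} component
by component, with datum \eqref{datum}. Since $\|Du\|^2=d_*+o(1)$, the
modification of $f$ plays no role.

By \eqref{apriori} and \eqref{par2},
$\sup_tk_n^{1/4}\rho_n^2=O(b^{-n/4})$. The series therefore converge
uniformly in $\cH^{9/8}$, and $(u,v)\in C([0,T],\cH^{9/8})$.

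Let $t>0$. For all large $n$ we have $t\ge t_n$, so
$\rho_n^2(t)\ge\frac23E_n(t)\ge\eps_n/6$ by Proposition \ref{P.lock}. If
$s>9/8$, then
\[
k_n^{2(s-1)}\eps_n\asymp k_n^{2s-9/4}\,b^{-n/4}\to\infty\qquad
\text{as }n\to\infty .
\]
This proves (i).

Twice the energy equals $\|\dot w\|^2+F(d_0)+\sum_{n\ge1}E_n$. The
derivative of $\|\dot w\|^2+F(d_0)$ is $(f(d_0)-c)\dot d_0=O(\eps_1)$, so
this part varies by $o(\eps_1)$ on $[0,T]$. The sum $\sum_nE_n$ is
$o(\eps_1)$ at time $0$, and is at least $\eps_1/4$ at time $T$. This
proves (ii).
\end{proof}

\section{Poisson commutation and independence of the functions $I_{\nu,r}$}

\begin{proof}[Proof of Theorem \ref{T.int}]
The function $I_{\nu,1}$ is conserved because $\Delta$ is. Each angular
momentum $u_{\nu,i}v_{\nu,j}-u_{\nu,j}v_{\nu,i}$ is the Wronskian of two
solutions of $\ddot y=-A^2\nu y$, so it is conserved too.

We now work on $V_\Sigma\times V_\Sigma$. Here $\Delta$ is rational, with
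$\Delta(\infty)=1$ and $\Delta(0)=-2H$. The residue theorem applied to
$\Delta/\kappa$ gives $\sum_\nu I_{\nu,1}=1+2H$.

The Taylor coefficients of $\Delta$ at infinity are in involution by
\cite[Theorems 2.4 and 2.8]{BHMPb}; see also \cite[Theorem 1.1]{CKV}. Thus
$\{\Delta(\kappa),\Delta(\kappa')\}=0$, and the $I_{\nu,1}$ commute with
each other. Let $r\ge2$. The angular momenta appearing in $I_{\nu,r}$
generate the simultaneous rotations of $u$ and $v$ in the first $r$
coordinates of $V_\nu$. These rotations preserve $\Delta$ and all the
$I_{\nu',r'}$ with $\nu'\ne\nu$. By Lagrange's identity they also preserve
$I_{\nu,r'}$ for $r'\ge r$. This accounts for all the remaining brackets.

To prove independence, note that near the origin \eqref{UVQ} gives
\[
I_{\nu,1}=\sum_i(\nu u_{\nu,i}^2+v_{\nu,i}^2)+O(|(u,v)|^4).
\]
Consider the point whose components in each $V_\nu$ are
$u=\eps(1,0,\dots,0)$ and $v=\eps(1,\dots,1)$. At this point, for
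$r\geq2$,
\[
\frac1{2\eps}\frac{\partial I_{\nu,1}}{\partial v_{\nu',i}}
=\delta_{\nu\nu'}+O(\eps^2),\qquad
\frac1{2\eps^3}\frac{\partial I_{\nu,r}}{\partial v_{\nu',i}}
=\delta_{\nu\nu'}\mathbf 1_{\{2\le i\le r\}} .
\]
As $\eps\to0$ this matrix tends to a block diagonal matrix with invertible
blocks. So the analytic function $\det(\partial I/\partial v)$ is not
identically zero, and it is nonzero on an open dense set.
\end{proof}

\appendix

\section{Canonical systems and Young's inequality}\label{app}

We state the two classical results used above. By a \emph{canonical system}
we mean a measurable function $\sH$ on $[0,\infty)$ whose values are real,
symmetric, nonnegative $2\times2$ matrices of trace one. For
$\kappa\in\C_+$, the equation
\[
\sJ Y'=-\kappa\,\sH Y,\qquad\sJ:=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\]
has, up to a constant factor, exactly one nonzero solution which is square
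integrable, in the sense that $\int_0^\infty Y^*\sH Y\dd x<\infty$. The
\emph{Weyl function} of $\sH$ is $\kappa\mapsto Y_1(0)/Y_2(0)$.

\begin{theorem}[de Branges \cite{dB}; see {\cite[Chapter 5]{Remling}}]
\label{T.dB}
Every holomorphic map $\C_+\to\C_+$ is the Weyl function of a canonical
system. Two canonical systems with the same Weyl function coincide almost
everywhere.
\end{theorem}

The second result is due to Young \cite{Young}. Let $G\in C^\theta$ and
$h\in C^\beta$, with $\theta,\beta\in(0,1]$ and $\theta+\beta>1$. Then the
Riemann-Stieltjes integral of $G$ against $h$ exists, and
\begin{equation}\label{young}
\Bigl|\int_t^{t'}G\dd h-G(t)\bigl(h(t')-h(t)\bigr)\Bigr|
\le C_{\theta+\beta}\,[G]_\theta[h]_\beta\,|t'-t|^{\theta+\beta}.
\end{equation}

\begin{thebibliography}{BHMP26b}

\bibitem[AP96]{AP}
A.~Arosio and S.~Panizzi.
\newblock On the well-posedness of the Kirchhoff string.
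\newblock {\em Trans. Amer. Math. Soc.}, 348:305--330, 1996.

\bibitem[BHMP26a]{BHMPa}
D.~Bambusi, E.~Haus, S.~Marrocco, and M.~Procesi.
\newblock On the integrability of the Kirchhoff-Pohozaev equation on tori
and the classification of its solutions.
\newblock {\em arXiv:2609.01891}, 2026.

\bibitem[BHMP26b]{BHMPb}
D.~Bambusi, E.~Haus, S.~Marrocco, and M.~Procesi.
\newblock Lax pair for the Kirchhoff-Pohozaev equation.
\newblock {\em arXiv:2610.34522}, 2026.

\bibitem[BM26]{BM}
C.~Boiti and R.~Manfrin.
\newblock A Kirchhoff equation with infinite conservation laws.
\newblock {\em Nonlinear Analysis}, 273:114219, 2026.

\bibitem[CDS79]{CDS}
F.~Colombini, E.~De~Giorgi, and S.~Spagnolo.
\newblock Sur les \'equations hyperboliques avec des coefficients qui ne
d\'ependent que du temps.
\newblock {\em Ann. Scuola Norm. Sup. Pisa (4)}, 6:511--559, 1979.

\bibitem[Chr05]{Christ}
M.~Christ.
\newblock Nonuniqueness of weak solutions of the nonlinear Schr\"odinger
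equation.
\newblock {\em arXiv:math/0503366}, 2005.

\bibitem[CKV26]{CKV}
L.~Campos, R.~Killip, and M.~Vi\c{s}an.
\newblock Existence and equicontinuity of solutions to the
Kirchhoff--Pohozaev wave equation.
\newblock {\em arXiv:2608.25047}, 2026.

\bibitem[dB68]{dB}
L.~de~Branges.
\newblock {\em Hilbert Spaces of Entire Functions}.
\newblock Prentice-Hall, 1968.

\bibitem[DH12]{DH}
H.~R. Dullin and H.~Han{\ss}mann.
\newblock The degenerate C.~Neumann system I: symmetry reduction and
convexity.
\newblock {\em arXiv:1205.1834}, 2012.

\bibitem[DS09]{DS}
C.~De~Lellis and L.~Sz\'ekelyhidi, Jr.
\newblock The Euler equations as a differential inclusion.
\newblock {\em Ann. of Math. (2)}, 170:1417--1436, 2009.

\bibitem[GG08]{GG08}
M.~Ghisi and M.~Gobbino.
\newblock Derivative loss for Kirchhoff equations with non-Lipschitz
nonlinear term.
\newblock {\em arXiv:0805.0244}, 2008.

\bibitem[GG09]{GG09}
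M.~Ghisi and M.~Gobbino.
\newblock Kirchhoff equations in generalized Gevrey spaces: local
existence, global existence, uniqueness.
\newblock {\em arXiv:0912.3690}, 2009.

\bibitem[GG22]{GG22}
M.~Ghisi and M.~Gobbino.
\newblock Global solutions to the Kirchhoff equation with spectral gap data
in the energy space.
\newblock {\em arXiv:2208.05400}, 2022.

\bibitem[Ise18]{Isett}
P.~Isett.
\newblock A proof of Onsager's conjecture.
\newblock {\em Ann. of Math. (2)}, 188:871--963, 2018.

\bibitem[Mos81]{Moser}
J.~Moser.
\newblock {\em Integrable Hamiltonian Systems and Spectral Theory}.
\newblock Lezioni Fermiane, Scuola Normale Superiore, Pisa, 1981.

\bibitem[Mum84]{Mumford}
D.~Mumford.
\newblock {\em Tata Lectures on Theta II}.
\newblock Birkh\"auser, 1984.

\bibitem[Poh85]{P}
S.~I. Poho{\v z}aev.
\newblock A quasilinear hyperbolic Kirchhoff equation.
\newblock {\em Differentsial'nye Uravneniya}, 21:101--108, 1985.

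\bibitem[Rem18]{Remling}
C.~Remling.
\newblock {\em Spectral Theory of Canonical Systems}.
\newblock De Gruyter, 2018.

\bibitem[Thi81]{Thimm}
A.~Thimm.
\newblock Integrable geodesic flows on homogeneous spaces.
\newblock {\em Ergodic Theory Dynam. Systems}, 1:495--517, 1981.

\bibitem[You36]{Young}
L.~C. Young.
\newblock An inequality of the H\"older type, connected with Stieltjes
integration.
\newblock {\em Acta Math.}, 67:251--282, 1936.

\end{thebibliography}
\end{document}
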